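# Optimal Randomized Composable Core-sets for Submodular Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider submodular maximization in two rounds of distributed computation. The elements are split at random among machines, each machine forwards a small *core-set*, and a coordinator picks a solution from the union of the core-sets. For a monotone function and a cardinality constraint $k$, the best polynomial-time ratio was known to lie between $0.545$, due to Mirrokni and Zadimoghaddam [16], and $1-1/e$. We show that it equals
$$\rho^*=\frac{4e-5-\sqrt{8e^2-28e+25}}{2e}=0.5600\ldots$$
Our algorithm achieves $\rho^*-\varepsilon$ with core-sets of size $k\cdot\mathrm{poly}(1/\varepsilon)$ and does not duplicate the data. The matching hardness holds in the value oracle model, even if duplication is allowed and the coordinator receives a small constant fraction of all elements. We also determine the best ratio for a computationally unbounded coordinator. It is $2-\sqrt2$ for monotone functions and $1/2$ for non-monotone ones, and the latter is achievable under every matroid constraint.

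## 1 Introduction

This paper is about maximizing a submodular function whose ground set is too large for one machine. Such instances arise when a few representatives must be chosen from a massive data set, as in clustering, coverage and summarization. Synchronization between machines is costly, so the most attractive algorithms communicate only once. Every machine reduces its share of the data to a small core-set, and a coordinator computes a solution from the union of the core-sets [17]. This takes two rounds of MapReduce.

If the data is split adversarially, small core-sets cannot guarantee a constant ratio [13]. Barbosa et al. [3] and Mirrokni and Zadimoghaddam [16] showed that a *random* split removes this obstacle, and the latter named the resulting summaries *randomized composable core-sets*. For a monotone objective and a cardinality constraint $k$, they proved that greedy core-sets of size $O(k)$ contain a solution of ratio roughly $2-\sqrt2\approx0.585$. They also gave a polynomial-time coordinator with ratio $0.545$, and showed that no small core-set beats $1-1/e\approx0.632$. Both positive results send each element to many machines. Liu and Vondrák [15] obtained $1/2-\varepsilon$ from a single random partition and a small shared sample. To our knowledge, none of these bounds has been improved.

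Less is known without monotonicity. Given an offline $\alpha$-approximation, Barbosa et al. [4] obtain roughly $\alpha/(1+2\alpha)$ for a matroid constraint, which is only $1/3$ even when $\alpha=1$. For a cardinality constraint they obtain roughly $0.232$ in polynomial time. Three questions therefore remain.

- *What is the best ratio of a polynomial-time two-round algorithm for a monotone objective? Can it reach the offline ratio $1-1/e$?*
- *How good a solution can the core-sets be guaranteed to contain, with or without monotonicity?*
- *Is duplication of the data needed for the best ratios?*

**Our contributions.** We answer the three questions. For a monotone objective, we construct core-sets of size $k\cdot\mathrm{poly}(1/\varepsilon)$ that turn any offline $\alpha$-approximation, $\alpha\ge 1-1/e$, into a two-round algorithm of ratio $\rho(\alpha)-\varepsilon$, where
$$\rho(\alpha)=\frac{5\alpha-1-\sqrt{25\alpha^2-22\alpha+5}}{2}.$$
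The greedy algorithm [19] gives $\rho(1-1/e)=\rho^*$, and exhaustive search gives $\rho(1)=2-\sqrt2$ (Theorem 3). We prove that both values are optimal (Theorem 10). For a non-monotone objective and a matroid constraint we obtain $\alpha/(1+\alpha)-\varepsilon$ (Theorem 14). This is optimal for $\alpha=1$, and it gives $0.286$ in polynomial time with the $0.401$-approximation of [5]. None of our algorithms duplicates the data. The table omits $\varepsilon$ terms.

| Objective, constraint | Coordinator | Previous ratio | Our ratio | Our hardness |
|---|---|---|---|---|
| monotone, cardinality | polynomial | $0.545$, with duplication [16] | $\rho^*\approx0.5600$ | $\rho^*$ |
| monotone, cardinality | unbounded | $2-\sqrt2$, with duplication [16] | $2-\sqrt2$ | $2-\sqrt2$ |
| non-monotone, matroid | unbounded | $1/3$ [4] | $1/2$ | $1/2$ |

The hardness results concern the model of Section 2, in which a party evaluates the objective only on elements it holds. We do not claim that our polynomial-time ratio for non-monotone objectives is optimal.

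**Our techniques.** We build on the streaming algorithm of Alaluf, Ene, Feldman, Nguyen and Suh [1]. It keeps a summary somewhat larger than $k$, ensures that each element is either *stored* or *rejected* for having low marginal value, and hands the summary to an arbitrary offline algorithm. The key to its analysis is a hybrid solution. This consists of the stored part of the optimum, together with a stored set that is scaled down uniformly to fill the room left by the rejected part. The value of the hybrid is concave in the scale.

We design the stored set specifically for this hybrid. If $K$ optimal elements are rejected, our set has about $2.67K$ elements (for $\alpha=1-1/e$). It is a local optimum of a potential that averages over all scales, in the style of the non-oblivious local search of Filmus and Ward [9]. The weights of the scales are chosen so that one application of Jensen's inequality gives $\rho(\alpha)$. The coordinator completes a random $K$-subset of this set offline. Completing a part of one machine's solution is also the approach of [4, 16], where that solution is greedy.

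To make nearly every element stored or rejected, earlier work repeats the random partition [1, 4, 16]. We instead simulate the repetitions inside each machine, using sample-and-prune [14] and the counting argument behind the sampling lemma of Gärtner and Welzl [11].

Our monotone hard instances start from a function that Huang, Kakimura, Mauras and Yoshida [12] used to prove a $2-\sqrt2$ bound for streaming. We smooth it, in the spirit of [20], so that a machine learns nothing from a small constant fraction of the optimum. We then replace its single special element by a hidden-set instance of the kind introduced by Nemhauser and Wolsey [18].

### 1.1 Additional related work

With more rounds, a ratio of $1-1/e-\varepsilon$ is achievable for monotone objectives [4, 14, 15]. Assadi and Khanna [2] study the number of rounds needed for maximum coverage under an adversarial partition. Summaries larger than $k$ also help in one-way communication between two players [8]. Fu, Zhang and Tao [10] recently identified $2-\sqrt2$ as the polynomial-query barrier for a different problem, submodular maximization with bounded recourse.

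## 2 Preliminaries

**Basic notation.** The ground set $V$ has $n$ elements, $1\le k\le n$, and $\mathrm{OPT}$ is a fixed optimal solution. We write $S+v$ and $S-v$ for $S\cup\{v\}$ and $S\setminus\{v\}$. The indicator vector of $S$ is $\mathbf 1_S$, the coordinate-wise maximum is $\vee$, and $(a)_+=\max\{a,0\}$. Ties are always broken by one fixed order of the elements. In the algorithms, $1/\varepsilon$ is an integer that is at least $3$.

**The model.** Each element is assigned independently to one of $m$ machines, chosen uniformly. Machine $i$ knows $n$, $m$ and $k$, receives a set $V_i$, and may query the objective on subsets of $V_i$. It sends the coordinator at most $s$ elements of $V_i$, possibly with some additional information. We call $s$ the *core-set size*. The coordinator may query subsets of the union $U$ of the core-sets, and it outputs a feasible subset of $U$. Ratios are in expectation. In our algorithms, the additional information only marks $O(1/\varepsilon)$ subsets of one core-set.

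For hardness we allow any *assignment of multiplicity $C\ge1$*. This means that the elements are assigned to sets of machines independently of each other and of the objective, and each element reaches each machine with probability at most $C/m$. This covers the duplication of [4, 16] and the shared sample of [15].

**Submodular functions.** Let $f(v\mid S)=f(S+v)-f(S)$. The function $f$ is *submodular* if $f(v\mid S)\ge f(v\mid T)$ whenever $S\subseteq T$ and $v\notin T$. It is *monotone* if all these marginals are non-negative. All our objectives are non-negative.

**The multilinear extension.** For $x\in[0,1]^V$, let $\mathtt R(x)$ contain each $v$ independently with probability $x_v$, and let $F(x)=\mathbb E[f(\mathtt R(x))]$. The derivative $\partial_vF(x)=\mathbb E[f(v\mid \mathtt R(x)-v)]$ does not depend on $x_v$ and is non-increasing in $x$. Moreover, $F$ is concave along non-negative directions [7]. We use two facts about random sets.

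**Lemma 1** ([1, Appendix D]). *Let $f$ be non-negative and submodular, and let $0\le a\le a'\le1$. If a random set $Y$ contains each element of $\mathrm{OPT}$ with probability at least $a'$ and each other element with probability at most $a$, then $\mathbb E[f(Y)]\ge(a'-a)f(\mathrm{OPT})$.*

**Lemma 2.** *Let $f$ be non-negative and submodular, let $|B|=b\ge 1$, and let $R$ be a uniformly random $j$-subset of $B$. Then $\mathbb E[f(R)]\ge F(\frac jb\mathbf 1_B)\ge\frac jb f(B)$.*

*Proof.* Let $a_i$ be the expected value of the first $i$ elements in a random ordering of $B$. By submodularity, $a_{i+1}-a_i$ is non-increasing. We have $F(\frac jb\mathbf 1_B)=\mathbb E[a_I]$ for a binomial variable $I$ of mean $j$, and this is at most $a_j$ by Jensen's inequality. The second inequality follows from the concavity of $t\mapsto F(t\mathbf 1_B)$ and from $f(\varnothing)\ge0$. ∎

## 3 Simplified Algorithm

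This section and the next prove our main algorithmic result.

**Theorem 3.** *Let* OfflineAlg *be an $\alpha$-approximation, $\alpha\in[1-1/e,1]$, for maximizing a non-negative monotone submodular function under a cardinality constraint. For every $\varepsilon>0$ and every number of machines, this problem has a two-round $(\rho(\alpha)-\varepsilon)$-approximation with core-set size $O(k\varepsilon^{-5}\log^3\varepsilon^{-1})$. Apart from $O(1/\varepsilon)$ calls of the coordinator to* OfflineAlg, *the running time is polynomial in $n$ and $1/\varepsilon$.*

For now we make two simplifying assumptions: all machines share one set $X\subseteq V$, and they have accurate estimates of certain weights. Section 4 removes both.

Write $\rho=\rho(\alpha)$. Define $\lambda>0$, $\gamma$, and a function $\nu$ on $[0,\lambda]$ by
$$\frac{\lambda(\lambda+2)}{\lambda+1}=\frac{3\alpha-1}{2\alpha-1},\qquad \gamma=\frac{2\alpha-1}{\lambda+1},\qquad \nu(t)=\begin{cases}1-\alpha+\gamma& t\le1,\\ \gamma& t>1.\end{cases}$$
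For $\alpha=1$ we get $\lambda=\sqrt2$, and for $\alpha=1-1/e$ we get $\lambda=2.665\ldots$ Since $\lambda$ decreases with $\alpha$, we always have $1<\lambda<3$. Also $0\le\nu\le1$. The next observation explains these choices.

**Observation 4.** *We have $\int_0^\lambda\nu(t)\,dt=\rho=\alpha-\gamma$. Every continuous concave function $h$ on $[0,\lambda]$ satisfies*
$$\int_0^\lambda\nu(t)h(t)\,dt+\gamma h(\lambda)\le\alpha h(1),$$
*with equality if $h$ is affine.*

*Proof.* The integral of $\nu$ is $1-\alpha+\gamma\lambda=\alpha-\gamma$. The equation defining $\lambda$ can be written as $(2\alpha-1)(\lambda+1)-\gamma=3\alpha-1$. Multiplying by $\gamma$ gives $\gamma^2+(3\alpha-1)\gamma=(2\alpha-1)^2$, whose positive root is $\alpha-\rho$.

Consider the measure with density $\nu$ and an additional atom of mass $\gamma$ at $\lambda$. Its total mass is $\alpha$. Its first moment is
$$\frac{1-\alpha}2+\frac{\gamma\lambda(\lambda+2)}2=\frac{1-\alpha}2+\frac{3\alpha-1}2=\alpha .$$
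Its mean is therefore $1$, and the claim is Jensen's inequality. ∎

The algorithm guesses the number of rejected optimal elements up to an error of $\varepsilon k$. Let $\Delta=\lceil\varepsilon k\rceil$ and $k'=k+\Delta-1\le(1+\varepsilon)k$. Let $\mathcal K$ be the set of multiples of $\Delta$ in $[0,k']$. It has at most $1/\varepsilon$ positive members. For a positive $K\in\mathcal K$, put $b=\lceil\lambda K\rceil\le3K\le6k$, and for every set $B$ define
$$x_B(t)=\frac{tK}{b}\mathbf 1_B\quad(0\le t\le\lambda),\qquad w_B(v)=\int_\varepsilon^\lambda\nu(t)\,\partial_vF(x_B(t))\,dt .$$
We suppress the dependence on $K$. We also use a set $D$ of $6k+1$ dummy elements, which never affect the value of a set.

Algorithm 1 runs a local search for each guess, with $J=\lceil18k\varepsilon^{-1}\ln(3/\varepsilon)\rceil$ iterations. Iteration $j$ uses an estimate $\tilde w_j$ of the weights $w_{B^j}$. This estimate is a function on all of $V\cup D$, and it is determined by $K$, $j$, $B^j$ and a random seed. The seed is fixed throughout this section. An execution is *accurate* if all its estimates, on all of $V\cup D$, have error at most $\eta=\varepsilon f(\mathrm{OPT})/k$.

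> **Algorithm 1: Select$(X)$**
>
> 1. For every positive $K\in\mathcal K$:
>    - Let $B^0$ consist of $b$ dummy elements.
>    - For $j=0,\dots,J-1$: let $v_j^+$ maximize $\tilde w_j$ over $(X\cup D)\setminus B^j$, let $v_j^-$ minimize $\tilde w_j$ over $B^j$, and set $B^{j+1}=B^j-v_j^-+v_j^+$.
>    - Let $B_K=B^j$ for the first $j$ that minimizes $\tilde w_j(v_j^+)-\tilde w_j(v_j^-)$.
> 2. Return the set $\mathrm{Sel}(X)$ of all non-dummy elements that served as some $v_j^+$, along with the sets $B_K$.

Note that $|\mathrm{Sel}(X)|\le J/\varepsilon$. We say that $X$ *accepts* $v\in V$ if $v\in\mathrm{Sel}(X+v)$, and that it *rejects* $v$ otherwise. In the simplified algorithm, each machine sends those of its elements that $X$ accepts, and one machine identifies the sets $B_K$. The coordinator then runs Algorithm 2, with $B_0=\varnothing$.

> **Algorithm 2: Combine$(U,\{B_K\})$**
>
> 1. For every $K\in\mathcal K$:
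>    - Draw a uniformly random $K$-subset $R_K$ of $B_K$ and delete its dummies.
>    - Run OfflineAlg on the function $T\mapsto f(R_K\cup T)-f(R_K)$, with ground set $U$ and budget $k'-K$. Call the result $T_K$.
>    - Let $S_K=R_K\cup T_K$. If $|S_K|>k$, replace $S_K$ by a uniformly random $k$-subset of it.
> 2. Return the best of the sets $S_K$.

We first show that a rejected element is hardly heavier than any element of $B_K$.

**Lemma 5.** *Suppose that the execution on $X$ is accurate and that $X$ rejects $o$. Then $w_{B_K}(o)\le w_{B_K}(v)+5\eta$ for every positive $K\in\mathcal K$ and every $v\in B_K$.*

*Proof.* Fix $K$ and consider the potential
$$\Phi(B)=\frac bK\int_\varepsilon^\lambda\frac{\nu(t)}tF(x_B(t))\,dt .$$
By multilinearity, $\Phi(B+v)-\Phi(B-v)=w_B(v)$ for all $B$ and $v$. Together with submodularity, this gives
$$\Phi(B^{j+1})-\Phi(B^j)=w_{B^j-v_j^-}(v_j^+)-w_{B^j}(v_j^-)\ge w_{B^j}(v_j^+)-w_{B^j}(v_j^-).$$
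The set $B^J$ has at most $6k$ elements, so $F(x_{B^J}(t))\le f(B^J)\le6f(\mathrm{OPT})$. Hence $\Phi(B^J)\le18\ln(3/\varepsilon)f(\mathrm{OPT})\le J\eta$, while $\Phi(B^0)\ge0$. Some $j$ therefore has $w_{B^j}(v_j^+)-w_{B^j}(v_j^-)\le\eta$. By accuracy, the index $j$ that defines $B_K$ has $\tilde w_j(v_j^+)-\tilde w_j(v_j^-)\le3\eta$.

The execution on $X+o$ never picks $o$. By induction on the iterations, it coincides with the execution on $X$, and $o$ is a candidate in each of its iterations. Thus, for the index $j$ that defines $B_K$,
$$\tilde w_j(o)\le\tilde w_j(v_j^+)\le\tilde w_j(v_j^-)+3\eta\le\tilde w_j(v)+3\eta .$$
Passing to the true weights costs another $2\eta$. ∎

The next lemma bounds the value of the hybrid solution.

**Lemma 6.** *Suppose that the execution on $X$ is accurate. Let $K\in\mathcal K$, and let $A,Z\subseteq\mathrm{OPT}$ be such that $|Z|\le K$ and $X$ rejects every element of $Z$. Then*
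$$\mathbb E\big[(1-\alpha)f(R_K)+\alpha f(R_K\cup A)\big]\ge\rho f(A\cup Z)-11\varepsilon f(\mathrm{OPT}).$$

*Proof.* If $K=0$, then $Z=\varnothing$ and the claim follows from $\alpha\ge\rho$. Otherwise, let $B=B_K$ and $\tau=f(A\cup Z)$, and define
$$g(t)=F(x_B(t)),\qquad h(t)=F(x_B(t)\vee\mathbf 1_A).$$
Monotonicity gives $g'\ge0$ and $g\le h$. The function $h$ is concave, because it is the multilinear extension of $f(\cdot\cup A)$ along a non-negative direction.

For every set $R$, monotonicity and submodularity give
$$\tau\le f(R\cup A\cup Z)\le f(R\cup A)+\sum_{o\in Z}f(o\mid R-o).$$
Taking the expectation over $R=\mathtt R(x_B(t))$ yields $\tau-h(t)\le\sum_{o\in Z}\partial_oF(x_B(t))$. We integrate this against $\nu$ and apply Lemma 5, averaged over $v\in B$:
$$\int_\varepsilon^\lambda\nu(t)(\tau-h(t))\,dt\le\sum_{o\in Z}w_B(o)\le\frac Kb\sum_{v\in B}w_B(v)+5K\eta\le\int_\varepsilon^\lambda\nu(t)g'(t)\,dt+10\varepsilon f(\mathrm{OPT}).$$
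The last step uses $g'(t)=\frac Kb\sum_{v\in B}\partial_vF(x_B(t))$ and $K\le2k$.

Now extend both integrals to $[0,\lambda]$. The left one grows by at most $\varepsilon f(\mathrm{OPT})$, and the right one does not decrease. Furthermore,
$$\int_0^\lambda\nu(t)g'(t)\,dt=(1-\alpha)(g(1)-g(0))+\gamma(g(\lambda)-g(0))\le(1-\alpha)g(1)+\gamma h(\lambda).$$
Rearranging and using both parts of Observation 4, we get
$$\rho\tau-11\varepsilon f(\mathrm{OPT})\le(1-\alpha)g(1)+\int_0^\lambda\nu(t)h(t)\,dt+\gamma h(\lambda)\le(1-\alpha)g(1)+\alpha h(1).$$
Finally, Lemma 2, applied to $f$ and to $f(\cdot\cup A)$, gives $g(1)\le\mathbb E[f(R_K)]$ and $h(1)\le\mathbb E[f(R_K\cup A)]$. ∎

We state the resulting guarantee for a general set $U$, as needed in Section 4.

**Proposition 7.** *Suppose that the execution on $X$ is accurate and that $U\supseteq\mathrm{Sel}(X)$. Let $O$ consist of the elements of $\mathrm{OPT}$ that belong to $U$ or are rejected by $X$. Then Algorithm 2 returns a feasible subset of $U$ of expected value at least $\rho f(O)-12\varepsilon f(\mathrm{OPT})$.*

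*Proof.* Let $Z$ be the set of rejected elements of $\mathrm{OPT}$, and let $A=O\setminus Z\subseteq U$. Take $K=\Delta\lceil|Z|/\Delta\rceil$. Then $|Z|\le K\le|Z|+\Delta-1$, so $K\in\mathcal K$ and $|A|\le k-|Z|\le k'-K$. Hence $A$ is feasible in the call to OfflineAlg for this $K$, and
$$\mathbb E[f(R_K\cup T_K)\mid R_K]\ge(1-\alpha)f(R_K)+\alpha f(R_K\cup A).$$
By Lemma 2, trimming to $k$ elements retains in expectation at least a fraction $k/k'\ge1-\varepsilon$ of the value. Lemma 6 completes the proof. ∎

In the simplified algorithm $O=\mathrm{OPT}$, so its ratio is at least $\rho-12\varepsilon$.

## 4 Complete Algorithm

We begin by supplying the estimates. Let $\kappa=\int_\varepsilon^\lambda\nu(t)\,dt\le1$. Draw $t\in[\varepsilon,\lambda]$ with density $\nu/\kappa$, and then draw $R=\mathtt R(x_{B^j}(t))$. We have $w_{B^j}(v)=\kappa\,\mathbb E[f(v\mid R-v)]$. In each iteration we draw $M$ such sets from a fresh part of the seed, and we let $\tilde w_j(v)$ be the corresponding empirical mean. The same sets serve for all $v$. Evaluating $\tilde w_j(v)$ requires only queries to subsets of $B^j+v$.

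**Observation 8.** *For a suitable $M=O(k^2\varepsilon^{-2}\log(n/\varepsilon))$ and every $X$, the execution on $X$ is accurate with probability at least $1-\varepsilon$.*

*Proof.* Every sample lies in $[0,f(\mathrm{OPT})]$. Given the earlier iterations, Hoeffding's inequality bounds the probability that one estimate errs by more than $\eta$ by $2\exp(-2M\varepsilon^2/k^2)$. The estimates for dummies are exact. Take a union bound over the $n$ elements and the at most $J/\varepsilon$ iterations. ∎

It remains to dispense with the shared set $X$. The following construction works for any procedure that, given $X$ and a seed, selects a set $\mathrm{Sel}(X)\subseteq X$ of size at most an integer $\ell$. Let $r=\lceil\varepsilon^{-1}\ln\varepsilon^{-1}\rceil$ and $p=1/(mr)$.

> **Algorithm 3: CoreSet$(V_i)$**
>
> 1. For each $v\in V_i$, independently draw a set $I_v\subseteq\{1,\dots,r\}$. Each non-empty $I$ has probability $mp^{|I|}(1-p)^{r-|I|}$, and $\varnothing$ has the remaining probability.
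> 2. For $j=1,\dots,r$, let $X_{i,j}=\{v\in V_i: j\in I_v\}$. Give $X_{i,j}$ an independent seed, which is used in all its acceptance tests.
> 3. Let $U_i$ consist of the elements of $V_i$ accepted by at least one of $X_{i,1},\dots,X_{i,r}$.
> 4. Send $\mathrm{Sel}(X_{i,1})$. If $|U_i|\le r^2\ell/\varepsilon$, send $U_i$ as well.

Step 1 is well defined, since the probabilities of the non-empty sets sum to $m(1-(1-p)^r)\le1$. The set $X_{1,1}$ takes over the role of $X$, even though only the first machine knows it.

**Lemma 9.** *Each $v\in V$ belongs to $U$ or is rejected by $X_{1,1}$ with probability at least $1-2\varepsilon$.*

*Proof.* Fix a machine $i$. An element lands on it and draws a given non-empty set $I$ with probability $p^{|I|}(1-p)^{r-|I|}$. Hence $X_{i,1},\dots,X_{i,r}$ are independent, and each contains every element of $V$ independently with probability $p$.

Let $\pi$ be the probability that such a sample, with a random seed, accepts $v$. If $\pi\le\varepsilon$, we are done. Suppose that $\pi>\varepsilon$, and condition on $v\in V_i$ for the rest of the proof. The sets $X_{i,j}+v$ do not depend on the random choices made for $v$. Therefore
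$$\Pr[v\notin U_i]=(1-\pi)^r\le\varepsilon .$$

Next consider an element $v'\ne v$. Whether $X_{i,j}$ accepts $v'$ is independent of the choices made for $v'$. Since $\Pr[v'\in V_i]=r\Pr[v'\in X_{i,j}]$,
$$\Pr[v'\in V_i\text{ and }X_{i,j}\text{ accepts }v']=r\Pr[v'\in X_{i,j}\text{ and }X_{i,j}\text{ accepts }v']=r\Pr[v'\in\mathrm{Sel}(X_{i,j})].$$
Summing over $v'$ and $j$ gives $\mathbb E|U_i-v|\le r^2\ell$. The machine withholds $U_i$ only if $|U_i-v|\ge r^2\ell/\varepsilon$, which has probability at most $\varepsilon$ by Markov's inequality. Thus $v\in U$ with probability at least $1-2\varepsilon$. ∎

*Proof of Theorem 3.* Every machine runs Algorithm 3, with Algorithm 1 as the selection procedure and $\ell=J/\varepsilon$. The first machine also identifies the sets $B_K$ of its execution on $X_{1,1}$, and the coordinator runs Algorithm 2 with these sets. The core-set size is at most $\ell+r^2\ell/\varepsilon=O(k\varepsilon^{-5}\log^3\varepsilon^{-1})$. All steps other than OfflineAlg take polynomial time.

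Define $O$ as in Proposition 7, with $X=X_{1,1}$. Lemmas 1 and 9 give $\mathbb E[f(O)]\ge(1-2\varepsilon)f(\mathrm{OPT})$. By Observation 8, outcomes in which the execution on $X_{1,1}$ is inaccurate contribute at most $\varepsilon f(\mathrm{OPT})$ to this expectation. We apply Proposition 7 to every other outcome of the first round. The expected value of the output is then at least
$$\rho(1-3\varepsilon)f(\mathrm{OPT})-12\varepsilon f(\mathrm{OPT})\ge(\rho-15\varepsilon)f(\mathrm{OPT}).$$
Rescaling $\varepsilon$ proves the theorem. ∎

## A Inapproximability

In this appendix, the machines may use unlimited computation and send unlimited additional information.

**Theorem 10.** *For every $\varepsilon>0$ there is $\xi>0$ such that the following holds for every $C\ge1$, all sufficiently large $k$, all $n\ge k/\xi$ and all $m\ge C^2/\xi$. Consider a two-round algorithm for the cardinality constraint $k$ that uses an assignment of multiplicity $C$ and has core-set size $s\le\xi n/m$.*

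*(a) Its ratio on monotone objectives is at most $2-\sqrt2+\varepsilon$.*

*(b) If the coordinator makes at most $2^{\xi k}$ queries, its ratio on monotone objectives is at most $\rho^*+\varepsilon$.*

*(c) Its ratio on non-monotone objectives is at most $1/2+\varepsilon$.*

Since $n$ may be polynomial in $k$, part (b) applies to polynomial-time coordinators. We may assume that the algorithm respects its size and query bounds on every oracle, by stopping it otherwise.

Fix a small $\delta\le1/6$ such that $1/\delta$ is an integer, and let $\xi=\delta^5$. Parts (a) and (b) use one construction with different parameters:

- For (a), let $\alpha=1$ and $c=\delta$.
- For (b), let $\alpha=1-1/e$ and $c=\frac{(\lambda-1)^2}{2(e+\lambda-1)}=0.316\ldots$

In both cases $\lambda,\gamma,\nu$ and $\rho$ are as in Section 3. Let $K=\lceil k/(1+c)\rceil$ and $L=k-K$. Then $L/K\to c$ as $k\to\infty$, and $\delta k/2\le L\le K$ for large $k$.

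Split $V$ into a fixed set $P$ of size $L/\delta^3$ and the rest $W$. Note that $|W|\ge n/2$. Choose independently a uniformly random $L$-subset $A\subseteq P$ and a uniformly random $K$-subset $Z\subseteq W$. The planted solution is $A\cup Z$. The machines will be unable to recognize $Z$, and in part (b) the coordinator will be unable to find $A$.

### A.1 The objective

Let $\sigma=1/(1+\lambda+\lambda^2/2)$. For $x\ge0$ define
$$u(x)=\begin{cases}\sigma(1+\lambda-x)&x\le\lambda,\\ \sigma e^{\lambda-x}&x>\lambda,\end{cases}\qquad d(x)=\frac\sigma2(\lambda-x)_+^2,\qquad h=1-u,\qquad g=h-d .$$
The functions $u$ and $d$ are non-negative, non-increasing, convex and continuously differentiable, and $u+d\le1$. Direct computation gives $g(0)=0$ and $g'=-u'-d'=u$. These functions make the analysis of Lemma 6 tight.

**Observation 11.** $h(1)-(1-\alpha)d(1)=\rho$.

*Proof.* We have $g'+h=1$ and $g(\lambda)=h(\lambda)$, and $h$ is affine on $[0,\lambda]$. By Observation 4,
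$$\rho=\int_0^\lambda\nu\,(g'+h)=(1-\alpha)g(1)+\gamma h(\lambda)+\int_0^\lambda\nu h=(1-\alpha)g(1)+\alpha h(1).$$
Now substitute $g=h-d$. ∎

To hide $A$, let $\chi(t)=e^{-t}$ for $t\le\delta$ and $\chi(t)=e^{-\delta}(1+\delta-t)$ for $\delta<t\le1$. This function is positive, decreasing and convex, and $\chi(t)\le e^{-t}$. For $Y\subseteq P$ let
$$\psi(Y)=\min\Big\{1-\delta,\;1-e^{-|Y\setminus A|/L}\chi\big(|Y\cap A|/L\big)\Big\},\qquad\psi_0(Y)=\min\big\{1-\delta,\;1-e^{-|Y|/L}\big\}.$$
Both partial derivatives of $(a,t)\mapsto1-e^{-a}\chi(t)$ are non-negative and non-increasing in both variables. Truncation preserves monotone submodularity, so $\psi$ is monotone and submodular. Also $\psi(\varnothing)=0$, $\psi(A)=1-\delta$, and
$$\psi(Y)=\psi_0(Y)\quad\text{whenever }|Y\cap A|\le\delta L\text{ or }|Y|\ge L/\delta. \tag{1}$$
In the second case both values equal $1-\delta$.

For $x\ge0$ and $y,z\in[0,1]$, let
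$$\Psi(x,y,z)=g(x+\min\{y,\delta\})+(y-\delta)_+\,u(x+\delta)+(z-\delta)_+\,d(x+\delta)+\min\{z,\delta\}.$$
The objective is $f(S)=\Psi(x,y,z)$, where
$$x=\frac{|S\cap(W\setminus Z)|}K,\qquad y=\frac{|S\cap Z|}K,\qquad z=\psi(S\cap P).$$

**Lemma 12.** *The function $f$ is non-negative, monotone and submodular. Moreover:*

*(i) $f(A\cup Z)\ge1-\delta$.*

*(ii) If $|S\cap Z|\le\delta K$, then $f(S)\le h(x)-(1-z)d(x)+2\delta$.*

*(iii) If $|S\cap Z|\le\delta K$ and $|S\cap P|\le\delta L$, then $f(S)$ equals $f_0(S):=g(|S\cap W|/K)+\psi_0(S\cap P)$.*

*Proof.* The function $\Psi$ is continuous, and its right partial derivatives are as follows. We have $\Psi_y=u(x+\min\{y,\delta\})$. The derivative $\Psi_z$ is $1$ for $z<\delta$ and $d(x+\delta)\le1$ otherwise. Using $u=-u'-d'$,
$$\Psi_x=\big[u(x+\min\{y,\delta\})-u(x+\delta)\big]+\big(1-(y-\delta)_+\big)\,|u'(x+\delta)|+\big(1-(z-\delta)_+\big)\,|d'(x+\delta)| .$$
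Since $u$ and $d$ are convex and non-increasing, all three derivatives are non-negative and non-increasing in each of $x,y,z$.

A marginal of $f$ is the integral of one of these derivatives over an interval. The length of the interval is either $1/K$ or a marginal of $\psi$. When $S$ grows, $x,y,z$ do not decrease and this length does not increase. Hence $f$ is monotone and submodular. It is non-negative because $f(\varnothing)=0$.

For (i), we have $\Psi(0,1,1-\delta)=1-\delta u(\delta)-2\delta d(\delta)+\delta\ge1-\delta$. For (ii), the bounds $y\le\delta$ and $0\le g'\le1$ give $f(S)\le g(x)+\delta+zd(x)+\delta$. For (iii), equation (1) gives $z=\psi_0(S\cap P)\le\delta$, so $f(S)=g(x+y)+z$. ∎

### A.2 The behavior of the algorithm

Below, $o(1)$ refers to $k\to\infty$ with $\delta$ and $C$ fixed, uniformly in $n$ and $m$.

**Lemma 13.** *With probability $1-o(1)$, the output $S$ satisfies $|S\cap Z|\le\delta K$, and in part (b) it also satisfies $\psi(S\cap P)=\psi_0(S\cap P)$.*

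*Proof.* We use a standard tail bound. A hypergeometric variable, or a sum of independent Bernoulli variables, with mean at most $\mu$ exceeds $t\ge e\mu$ with probability at most $(e\mu/t)^t$. Note that $e\delta<1/2$.

Define an *ideal execution* with the same assignment and random bits as the real one. In it, the machines query $f_0$, and the coordinator queries the function obtained from $f$ by replacing $\psi$ with $\psi_0$. The first round of the ideal execution is independent of $Z$, and the entire ideal execution is independent of $A$.

Let $\pi=C/m\le\delta^5$. The probability that some machine receives more than $\delta K$ elements of $Z$ or more than $\delta L$ elements of $P$ is at most
$$m\Big[(e\pi/\delta)^{\delta K}+(e\pi/\delta^4)^{\delta L}\Big]\le2eC\delta^{-4}(e\delta)^{\delta L-1}=o(1).$$
If no machine does, Lemma 12(iii) shows that the real and ideal first rounds coincide.

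The ideal set $U$ has at most $\xi n\le\delta^2|W|$ elements and is independent of $Z$. It therefore contains more than $\delta K$ elements of $Z$ with probability at most $(e\delta)^{\delta K}=o(1)$. Since $S\subseteq U$, this proves the first claim.

For part (b), regard the output as one more query. If $Y\subseteq P$ is fixed and $|Y|<L/\delta$, then $\mathbb E|Y\cap A|\le\delta^2L$. By (1), every fixed $Y\subseteq P$ thus has $\Pr[\psi(Y)\ne\psi_0(Y)]\le2^{-\delta L}$. The queries of the ideal coordinator are independent of $A$. So $\psi$ and $\psi_0$ agree on all of them, except with probability at most $(2^{\xi k}+1)2^{-\delta L}=o(1)$. When they agree and the first rounds coincide, the real coordinator makes the same queries, receives the same answers and returns the same set. ∎

*Proof of Theorem 10.* Consider an output $S$ as in Lemma 13. It has $x\le k/K\le1+c$.

In part (a), Lemma 12(ii), the bound $0\le h'\le1$ and Observation 11 give
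$$f(S)\le h(1+\delta)+2\delta\le\rho(1)+3\delta .$$

In part (b), we have $|S\cap P|\le k-xK=L+(1-x)K$. Hence $1-z\ge e^{-1+(x-1)K/L}$, and Lemma 12(ii) gives
$$f(S)\le1-\varphi(x)+2\delta+o(1),\qquad\text{where }\varphi(x)=u(x)+e^{-1+(x-1)/c}\,d(x).$$
We claim that $x=1$ minimizes $\varphi$ on $[0,1+c]$. On this interval, $\theta=(\lambda-x)/c$ is larger than $4$, because $\lambda>2.66$ and $c<0.32$. Therefore
$$\varphi''(x)=\frac\sigma2e^{-1+(x-1)/c}(\theta^2-4\theta+2)>0 .$$
Moreover, the choice of $c$ gives
$$\varphi'(1)=-\sigma+\frac\sigma e\left(\frac{(\lambda-1)^2}{2c}-(\lambda-1)\right)=0,$$
which proves the claim. By Observation 11, $1-\varphi(1)=\rho^*$. Thus $f(S)\le\rho^*+2\delta+o(1)$.

In both parts, Lemma 12(i) shows that the ratio, averaged over $A$ and $Z$, is at most $(\rho+3\delta)/(1-\delta)+o(1)$. Some fixed choice of $A$ and $Z$ obeys the same bound. Taking $\delta$ small enough proves (a) and (b).

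For part (c) we use the function of [1, Appendix B], which originates in [6]. Fix an element $v^*$, and let $Z$ be a uniformly random $(k-1)$-subset of $V-v^*$. Let $f(S)=|S|$ if $v^*\notin S$, and $f(S)=k+|S\cap Z|$ otherwise. All marginals are non-increasing, so $f$ is submodular. Also $f(Z+v^*)=2k-1$.

A machine that does not hold $v^*$ behaves as it would on the function $S\mapsto|S|$. On that function, the union of all core-sets has at most $\xi n$ elements and is independent of $Z$. In addition, any given element shares a machine with $v^*$ with probability at most $m(C/m)^2\le\xi$. Consequently,
$$\mathbb E|U\cap Z|\le k\Big(\frac{\xi n}{n-1}+\xi\Big)\le3\xi k .$$
The output has value at most $k+|U\cap Z|$. The ratio is therefore at most $(1+3\xi)k/(2k-1)$, which is below $1/2+\varepsilon$ for small $\xi$ and large $k$. ∎

## B Algorithm for Non-monotone Objectives

We now allow a non-monotone objective and a matroid constraint of rank $k$. Each party may test the independence of sets of elements that it holds. As in [1], we can do without monotonicity because the solution responsible for the rejections contains each element with only a small probability.

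**Theorem 14.** *Let* OfflineAlg *be an $\alpha$-approximation, $\alpha\in(0,1]$, for maximizing a non-negative submodular function under a matroid constraint. For every $\varepsilon>0$ and every number of machines, this problem has a two-round $(\frac\alpha{1+\alpha}-\varepsilon)$-approximation with core-set size $O(k\varepsilon^{-3}\log^2\varepsilon^{-1})$. It runs in polynomial time apart from one call to* OfflineAlg.

Let $\mathrm{Sel}(X)$ be the greedy solution on $X$. It repeatedly adds the element of largest marginal value among those that preserve independence, as long as this value is positive. The machines run Algorithm 3 with this procedure and $\ell=k$. The coordinator returns the better of $\mathrm{Sel}(X_{1,1})$ and the output of OfflineAlg on $U$. The following lemma provides the hybrid solution.

**Lemma 15.** *Let $S=\mathrm{Sel}(X)$. Let $A$ and $Z$ be disjoint sets such that $A\cup Z$ is independent and $X$ rejects every element of $Z$. Then some independent set $I\subseteq S\cup A$ satisfies $f(I)+f(S)\ge f(S\cup A\cup Z)$.*

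*Proof.* Let $w(v)>0$ be the marginal value of $v\in S$ at the time it was added. These values are non-increasing along the greedy order. Start with $S'=\varnothing$, scan $S$ in this order, and add $v$ to $S'$ whenever $A\cup S'\cup\{v\}$ is independent. Then $I=A\cup S'$ is independent and $S\cap A\subseteq S'$. Also $S\cap Z=\varnothing$, because $X$ accepts the elements of $S$.

Fix $\theta>0$. Let $S_\theta$ be the prefix of $S$ on which $w\ge\theta$, and let $Z_\theta=\{o\in Z:f(o\mid S)\ge\theta\}$. We claim that $S_\theta$ spans every $o\in Z_\theta$. The greedy execution on $X+o$ never picks $o$, so it coincides with the execution on $X$. If $S_\theta+o$ were independent, then since $f(o\mid S_\theta)\ge\theta$, this execution would follow $S_\theta$ with an element of marginal value at least $\theta$. That contradicts the definition of $S_\theta$.

By construction, $A\cup(S'\cap S_\theta)$ spans $S_\theta$. It therefore spans the independent set $A\cup Z_\theta$, which implies $|Z_\theta|\le|S'\cap S_\theta|$. Integrating over $\theta>0$ and using submodularity and $f(\varnothing)\ge0$, we get
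$$\sum_{o\in Z}f(o\mid S)\le\sum_{v\in S'}w(v)\le f(S').$$
Since $Z$ is disjoint from $S\cup A$, it follows that $f(S\cup A\cup Z)\le f(S\cup A)+f(S')$. Finally, $I\cup S=S\cup A$ and $I\cap S=S'$, so submodularity bounds the right side by $f(I)+f(S)$. ∎

*Proof of Theorem 14.* The core-set size is at most $k+r^2k/\varepsilon$. Let $S=\mathrm{Sel}(X_{1,1})$, let $Z$ consist of the elements of $\mathrm{OPT}$ rejected by $X_{1,1}$, and let $A=(\mathrm{OPT}\cap U)\setminus Z$. The set $I$ of Lemma 15 lies in $U$. Given the first round, the expected value of the output is therefore at least
$$\max\{f(S),\alpha f(I)\}\ge\frac\alpha{1+\alpha}\big(f(S)+f(I)\big)\ge\frac\alpha{1+\alpha}f(S\cup A\cup Z).$$
By Lemma 9, the set $S\cup A\cup Z$ contains each element of $\mathrm{OPT}$ with probability at least $1-2\varepsilon$. Any other element belongs to it only if it belongs to $X_{1,1}$, which has probability $p\le\varepsilon$. Lemma 1 gives $\mathbb E[f(S\cup A\cup Z)]\ge(1-3\varepsilon)f(\mathrm{OPT})$, and rescaling $\varepsilon$ completes the proof. ∎
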